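\documentclass[final,leqno]{siamltex}
\usepackage{amsmath,amssymb,amsfonts}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\kn}[1]{\|#1\|_{(k)}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cI}{\mathcal{I}}

\title{Optimal Restricted Isometry Constants over All Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Restricted Isometry Constant (RIC) of an $n\times N$ matrix is the largest relative change it makes to the squared length of a vector with $k$ nonzero entries. Random matrices have the smallest known RICs, but the lower bounds valid for every matrix have left room for much better designs. We determine the smallest RIC of any real matrix, including the leading constant, when $N/k\to\infty$ and $k$ exceeds a fixed power of $\ln(N/k)$. For $\epsilon$ bounded away from one, the least number of rows with which RIC $\epsilon$ can be achieved is asymptotic to $[1/N+J(\epsilon)/(k\ln(N/k))]^{-1}$, where $J$ is an elementary function with $J(\epsilon)\sim\epsilon^2/4$ at zero. Suitably scaled, random tight frames attain this value, and so do Gaussian matrices when $n/N\to0$. The lower bound is obtained by selecting columns one at a time, with probabilities that evolve as martingales.
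\end{abstract}

\pagestyle{myheadings}
\thispagestyle{plain}
\markboth{OPTIMAL RESTRICTED ISOMETRY CONSTANTS}{OPTIMAL RESTRICTED ISOMETRY CONSTANTS}

\section{Introduction}\label{sec:intro}
Many recovery guarantees in compressed sensing assume that the measurement matrix nearly preserves the length of every sparse vector \cite{CT}. Write $\chi^N(k)$ for the set of vectors in $\mathbb{R}^N$ with at most $k$ nonzero entries. The upper and lower Restricted Isometry Constants (RICs) of a real $n\times N$ matrix $A$ are
\begin{align*}
U(k,n,N;A)&:=\max\{\|Ax\|_2^2: x\in\chi^N(k),\ \|x\|_2=1\}-1,\\
L(k,n,N;A)&:=1-\min\{\|Ax\|_2^2: x\in\chi^N(k),\ \|x\|_2=1\},
\end{align*}
and the symmetric RIC $R(k,n,N;A)$ is the larger of the two. We shorten these to $U(A)$, $L(A)$ and $R(A)$. The limits of what matrix design can achieve are
\[
R^*(k,n,N):=\min_{A\in\mathbb{R}^{n\times N}}R(A),\qquad
n^*(k,N,\epsilon):=\min\{n: R^*(k,n,N)\le\epsilon\}.
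\]
Three lines of work bear on these quantities:
\begin{itemize}
\item Increasingly accurate upper bounds for the Gaussian ensemble \cite{CT,BCT,BT,Stojnic}. Bah and Tanner \cite{BT} observed that no large rectangular matrix was known to satisfy smaller bounds than theirs.
\item Explicit constructions, which still need far more rows than random matrices; see \cite{KM} for recent progress.
\item Lower bounds valid for every matrix. These show that $n^*$ is at least of order $k\ln(N/k)$ \cite{GG,FPRU} and at least of order $\min(k/\epsilon^2,N)$ \cite{FR}. The problem of determining $R^*$ is posed in \cite{SB}.
\end{itemize}

Gaussian matrices need of the order of $\epsilon^{-2}k\ln(N/k)$ rows. The first and third lines of work are therefore separated by a constant factor for fixed $\epsilon$, and by an unbounded factor as $\epsilon\to0$. This manuscript closes the gap. Theorem~\ref{thm:opt} gives $R^*$ and $n^*$ up to a factor $1+o(1)$; in particular,
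\[
n^*(k,N,\epsilon)=(4+o(1))\,\epsilon^{-2}k\ln(N/k)
\]
when $\epsilon\to0$, the right side is $o(N)$, and $k$ is at least polylogarithmic in $N/k$. Theorems~\ref{thm:lower} and~\ref{thm:random} treat $L$ and $U$ separately. To leading order, no matrix improves on a random one.

Section~\ref{sec:main} states the bounds and Section~\ref{sec:construct} explains how they are constructed. Earlier results are compared with them in Section~\ref{sec:prior}. Section~\ref{sec:prop} interprets the bounds under proportional growth, and Section~\ref{sec:cs} draws the consequences for compressed sensing. The main proofs are in the Appendix.

\section{RIC Bounds}\label{sec:bounds}
Throughout we write
\begin{equation}\label{eq:tau}
\ell:=\ln(N/k),\qquad \tau:=k\ell\left(\frac1n-\frac1N\right),
\end{equation}
and $C_0$ is the absolute constant of Proposition~\ref{prop:sample}.

\begin{definition}[Sparse Asymptotics]\label{def:sparse}
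A sequence of pairs $(k,N)$ follows sparse asymptotics if $\ell\to\infty$ and $k\ge\ell^{C_0}$. A sequence of problem sizes $(k,n,N)$ with $n<N$ does so if, in addition, $\tau$ is bounded and $k\ell=o(N-n)$.
\end{definition}

This includes every $k=o(N)$ with $k\ge(\ln N)^{C_0}$. The parameter $\tau$ may tend to zero at any rate. The condition $k\ell=o(N-n)$ is automatic if $n/N$ is bounded away from one, because $k\ell/N=\ell e^{-\ell}\to0$.

\subsection{Optimal RIC Bounds}\label{sec:main}
We first define the functions that appear in the bounds.

\begin{definition}\label{def:main}
Let $\psi(\lambda):=\frac12(\lambda-1-\ln\lambda)$. For $\tau>0$ let $\lambda^{min}(\tau)<1<\lambda^{max}(\tau)$ be the two solutions of $\psi(\lambda)=\tau$, and set
\[
\cL(\tau):=1-\lambda^{min}(\tau),\quad \cU(\tau):=\lambda^{max}(\tau)-1,\quad
\cR(\tau):=\frac{\lambda^{max}(\tau)-\lambda^{min}(\tau)}{\lambda^{max}(\tau)+\lambda^{min}(\tau)}.
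\]
For $\epsilon\in(0,1)$ set
\[
J(\epsilon):=\psi\left(\frac{1-\epsilon}{2\epsilon}\,\ln\frac{1+\epsilon}{1-\epsilon}\right).
\]
\end{definition}

The functions $\cL$, $\cU$ and $\cR$ are continuous and strictly increasing, and each is asymptotic to $2\sqrt\tau$ as $\tau\to0$. For $\gamma>1$ the equation $\psi(\gamma\lambda)=\psi(\lambda)$ has the unique solution $\lambda=\ln\gamma/(\gamma-1)$. Taking $\gamma=(1+\epsilon)/(1-\epsilon)$ shows that $J$ is the inverse function of $\cR$.

\begin{theorem}\label{thm:opt}
If $(k,n,N)$ follows sparse asymptotics, then
\begin{equation}\label{eq:Rstar}
R^*(k,n,N)=(1+o(1))\,\cR(\tau).
\end{equation}
If $(k,N)$ follows sparse asymptotics and $\epsilon_0<1$ is fixed, then, uniformly in $\epsilon\in(0,\epsilon_0]$,
\begin{equation}\label{eq:nstar}
n^*(k,N,\epsilon)=(1+o(1))\left[\frac1N+\frac{J(\epsilon)}{k\ln(N/k)}\right]^{-1}.
\end{equation}
\end{theorem}

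Rescaling $A$ trades $L$ against $U$, so separate bounds on them require a normalisation. We take $\|A\|_F^2=N$, which holds for every matrix with unit columns.

\begin{theorem}\label{thm:lower}
In the sparse asymptotics, every sequence of $n\times N$ matrices with $\|A\|_F^2=N$ and $R(A)\le\ell\sqrt\tau$ satisfies
\[
L(A)\ge(1-o(1))\,\cL(\tau)\quad\text{and}\quad U(A)\ge(1-o(1))\,\cU(\tau).
\]
\end{theorem}

The assumption $R(A)\le\ell\sqrt\tau$ excludes only matrices whose symmetric RIC already exceeds both bounds by a factor tending to infinity.

By a \emph{random tight frame} we mean $\sqrt{N/n}$ times the first $n$ rows of a Haar distributed orthogonal matrix of size $N\times N$.

\begin{theorem}\label{thm:random}
Let $A$ be a random tight frame, or let $n/N\to0$ and let $A$ have i.i.d.\ $\mathcal{N}(0,1/n)$ entries. In the sparse asymptotics,
\[
L(A)/\cL(\tau)\to1\quad\text{and}\quad U(A)/\cU(\tau)\to1
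\]
in probability.
\end{theorem}

The upper bounds in Theorem~\ref{thm:random} follow from the usual union bound over a net. The substance of the manuscript is Theorem~\ref{thm:lower}.

Some lower bound on $k$ is necessary. When $n$ is a power of four, Kerdock codes give $N=n(n/2+1)$ unit vectors in $\mathbb{R}^n$ whose inner products are at most $n^{-1/2}$ in absolute value \cite{CCKS}. For this matrix $R(A)\le(k-1)/\sqrt n$, which is $o(\sqrt\tau)$ if $k=o(\ell)$. We have not optimised $C_0$, and we leave open whether $k/\ell\to\infty$ suffices.

\subsection{Discussion on the Construction of the Lower Bounds}\label{sec:construct}
If $X$ is any random vector in $\chi^N(k)$, then
\begin{equation}\label{eq:ratio}
(1-L(A))\,\E\|X\|_2^2\le\E\|AX\|_2^2\le(1+U(A))\,\E\|X\|_2^2 .
\end{equation}
We therefore look for sparse random vectors whose second moments favour, or avoid, the row space of $A$.

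Errors are measured in the norm $\kn{M}$, defined as the largest spectral norm of a submatrix of $M$ with at most $k$ rows and at most $k$ columns. For a vector it is the Euclidean norm of the $k$ entries of largest magnitude. If $G$ is symmetric and $k\ge2$, then
\begin{equation}\label{eq:three}
\kn{G}\le3\max\{|x^TGx|: x\in\chi^N(k),\ \|x\|_2=1\}.
\end{equation}
Indeed, the rows and the columns of a submatrix can each be split into three sets of size at most $k/2$, and each of the nine resulting blocks lies in a principal $k\times k$ submatrix.

\subsubsection{Sparse vectors with prescribed second moments}
The following proposition is the main tool.

\begin{proposition}\label{prop:sample}
There is an absolute constant $C_0$ with the following property. Fix a unit vector $\bar c\in\mathbb{R}^m$ and a strictly lower triangular $m\times m$ matrix $\bar q$ with $\|\bar q\|_F<1$, and put $a:=\bar c^T\bar q\,\bar c$ and $b:=\|\bar q^T\bar c\|_2^2$. Let $\ell$ be sufficiently large in terms of $\bar c$ and $\bar q$, and let $k\ge\ell^{C_0}$. If $B$ is a symmetric $N\times N$ matrix with
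\begin{equation}\label{eq:Bhyp}
\|B\|_F^2\le2k\ell\quad\text{and}\quad\kn{B}\le\ell^5k/N,
\end{equation}
then there is a random vector $X\in\chi^N(k)$, taking finitely many values, such that for every symmetric $G$
\begin{equation}\label{eq:sample}
\left|\E\,X^TGX-\frac1N\tr\big[G(I+2aB+bB^2)\big]\right|\le\ell^{-2}\kn{G}.
\end{equation}
\end{proposition}

The constant $2$ in \eqref{eq:Bhyp} has a simple interpretation. Let $\zeta_1,\dots,\zeta_m$ be independent $\mathcal{N}(0,I/N)$ vectors, and let $x_r=\zeta_r+\sum_{r'<r}\bar q_{rr'}B\zeta_{r'}$. Then $\sum_r\bar c_rx_r$ has covariance $(I+2aB+bB^2)/N$. The relative entropy of $(x_r)$ with respect to $(\zeta_r)$ is $\frac12\|\bar q\|_F^2\|B\|_F^2$, which is less than $k\ell\sim\ln\binom Nk$. So a sparse vector can imitate this Gaussian vector whenever the choice of its support carries enough entropy.

The vector $X$ is built in $k$ steps, each of which selects at most one signed coordinate. After every step the selection probabilities of the later steps are multiplied by factors of conditional mean one, which produces the required drift. A probability is frozen if it grows by nearly the factor $N/k$. All probabilities then stay well below $1/k$, and averages taken with them are controlled by the norm $\kn{\cdot}$. This control takes the place of randomness in the matrix. The Frobenius bound in \eqref{eq:Bhyp} ensures that the frozen probabilities have negligible total mass.

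Several of these ingredients have antecedents. Building a near-optimiser of a random function in small increments is the method of \cite{GL,Subag,Montanari}. Multiplicative martingale reweighting is the mechanism of Eldan's stochastic localization \cite{Eldan}. That an iteration can behave on a deterministic matrix, up to random signs, as it does on a random one is suggested by the universality results of \cite{DLS}. No result of these papers is used in our proofs.

As a first application we bound the spread of the sparse eigenvalues of any symmetric matrix.

\begin{corollary}\label{cor:sym}
Let $(k,N)$ follow sparse asymptotics and let $G$ be a symmetric $N\times N$ matrix of trace zero. The maximum and the minimum of $x^TGx$ over unit vectors $x\in\chi^N(k)$ differ by at least $(4-o(1))\sqrt{k\ell}\,\|G\|_F/N$.
\end{corollary}

\begin{proof}
Normalise so that $\|G\|_F=N$. The maximum is nonnegative and the minimum is nonpositive. We may assume that they differ by at most $4\sqrt{k\ell}$, so that $\kn{G}\le12\sqrt{k\ell}$ by \eqref{eq:three}. Choose
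\begin{equation}\label{eq:flat}
\bar c=m^{-1/2}(1,\dots,1)^T,\qquad \bar q_{rr'}=\sqrt2/m\quad(r'<r),
\end{equation}
for which $\|\bar q\|_F^2=1-1/m$, $a=(1-1/m)/\sqrt2$ and $b\le1$. Proposition~\ref{prop:sample} applies to $B=\pm\sqrt{2k\ell}\,G/N$ and gives vectors $X_\pm$. Testing against $I$ gives $\E\|X_\pm\|_2^2=1+o(1)$. Testing against $G$ and subtracting gives
\[
\E X_+^TGX_+-\E X_-^TGX_-=4(1-1/m+o(1))\sqrt{k\ell}.
\]
The claim follows because $m$ is arbitrary.
\end{proof}

The Gaussian orthogonal ensemble attains the constant $4$ \cite{DJPY}.

\subsubsection{Choice of the drift}
The choice \eqref{eq:flat} suffices when $\tau\to0$. Otherwise we discretise the drift of least energy that turns a standard Brownian motion into a process with terminal law $\mathcal{N}(0,\lambda)$, a special case of F\"ollmer's drift \cite{Follmer}.

\begin{lemma}\label{lem:drift}
Let $\lambda>0$, let $\bar c=m^{-1/2}(1,\dots,1)^T$, and let $Q$ be the strictly lower triangular $m\times m$ matrix with $Q_{rr'}=(\lambda-1)/(m+(\lambda-1)r')$ for $r'<r$. As $m\to\infty$,
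\[
\|Q\|_F^2\to2\psi(\lambda)\quad\text{and}\quad\|\bar c+Q^T\bar c\|_2^2\to\lambda .
\]
\end{lemma}

\begin{proof}
Put $g(u)=1+(\lambda-1)u$. The $r$th entry of $\bar c+Q^T\bar c$ is $m^{-1/2}\lambda/g(r/m)$. The two quantities are therefore Riemann sums for
\[
\int_0^1\frac{(\lambda-1)^2(1-u)}{g(u)^2}\,du=\lambda-1-\ln\lambda
\quad\text{and}\quad
\int_0^1\frac{\lambda^2}{g(u)^2}\,du=\lambda,
\]
respectively.
\end{proof}

If $A^TA$ is a multiple of a projection $P$ of rank $n=o(N)$, then the Frobenius bound in \eqref{eq:Bhyp} allows $B\approx\sqrt{2\tau}P$. Lemma~\ref{lem:drift} then reaches every $\lambda$ with $\psi(\lambda)<\tau$. General matrices are handled by truncating the spectrum of $A^TA$.

\subsection{Prior RIC Bounds}\label{sec:prior}
We recall the two standard lower bounds for arbitrary matrices. The first comes from Gelfand widths, and the second extends the Welch bound \cite{Welch}.

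\begin{theorem}[{\cite{GG,FPRU}, \cite[Chapters 6 and 10]{FR}}]\label{thm:prior}
There are absolute constants $c,C,\epsilon_*>0$ such that, if $2\le k\le N$, $N\ge Cn$ and $R(k,n,N;A)\le\epsilon\le\epsilon_*$, then
\[
n\ge c\,k\ln(N/k)\quad\text{and}\quad n\ge c\,k/\epsilon^2 .
\]
\end{theorem}

Further deterministic bounds are given in \cite{SB}. In Theorem~\ref{thm:opt} the factors $\ln(N/k)$ and $\epsilon^{-2}$ multiply, and the constant is exact. We know of no earlier proof that even the order $\epsilon^{-2}k\ln(N/k)$ of the upper bound \cite{BDDW} is necessary for all matrices.

For the related Johnson--Lindenstrauss problem, the optimal order was found by Larsen and Nelson \cite{LN}, and the sharp constant of the distributional version by Burr, Gao and Knoll \cite{BGK}. The hard vectors in those problems may be chosen freely, whereas here they must lie in $\chi^N(k)$.

The remaining results concern particular ensembles. The Gaussian upper bounds of \cite{CT,BCT,BT} were improved by Stojnic \cite{Stojnic}, and a replica calculation is given in \cite{SK}. Li, Xu and Gu \cite{LXG} proved lower bounds on the RICs of Gaussian matrices. Closest to Theorem~\ref{thm:random} is the work of Dong, Jiang, Pham and Yao \cite{DJPY}, who showed that $U(A)-\cU(\tau)\to0$ for Gaussian $A$ when $k$ is fixed and $n$ is proportional to $\ln N$. These arguments rely on the distribution of the entries. Theorem~\ref{thm:lower} makes no such assumption, and so it also applies to partial Fourier matrices, equiangular tight frames and numerically optimised designs.

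\subsection{Proportional-Growth Interpretations}\label{sec:prop}
The bounds of \cite{BCT,BT} are stated for $n/N\to\delta$ and $k/n\to\rho$, with $(\delta,\rho)\in(0,1)^2$. In this setting $\tau$ converges to
\[
\tau(\delta,\rho):=(1-\delta)\,\rho\ln\frac1{\delta\rho}.
\]

\begin{corollary}\label{cor:prop}
For every $\theta\in(0,1)$ there is an $\alpha>0$ such that, if $\delta\rho\le\alpha$, $\delta\le1-\theta$ and $\tau(\delta,\rho)\le1/\theta$, then every limit point of $R^*(k,n,N)/\cR(\tau(\delta,\rho))$ under proportional growth lies in $[1-\theta,1+\theta]$.
\end{corollary}

\begin{proof}
Otherwise there are counterexamples with $\delta\rho\to0$. Taking one sufficiently large problem size from each gives a sequence that follows sparse asymptotics and violates \eqref{eq:Rstar}.
\end{proof}

Two of the limits studied in \cite{BT2} illustrate this. If $\delta$ is fixed and $\rho\to0$, the optimal RIC is asymptotic to $2\sqrt{(1-\delta)\rho\ln(1/\rho)}$. If instead $\delta,\rho\to0$ with $\rho\ln(1/\delta)\to\tau_0>0$, the equations defining the bounds of \cite{BCT} reduce to $\psi(\lambda)=\tau_0$. In this second limit the Gaussian bounds of \cite{BCT}, and hence their refinement in \cite{BT}, are optimal among all matrices in the sense of Theorem~\ref{thm:lower}. We do not determine the limit of $R^*$ at a fixed $(\delta,\rho)$.

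\subsection{Implications for Sparse Approximation and Compressed Sensing}\label{sec:cs}
Suppose a recovery theorem assumes $R(k,n,N;A)\le\epsilon$ for a fixed $\epsilon$. By \eqref{eq:nstar}, the smallest number of measurements for which any matrix satisfies the assumption is asymptotic to $k\ln(N/k)/J(\epsilon)$. Table~\ref{tab:J} lists some values.

\begin{table}[h]
\centering
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
$\epsilon$ & $0.1$ & $1/3$ & $\sqrt2-1$ & $1/2$ & $1/\sqrt2$ & $0.9$\\
\hline
$1/J(\epsilon)$ & $398$ & $33.5$ & $20.8$ & $13.5$ & $5.37$ & $2.05$\\
\hline
\end{tabular}
\caption{The limit of $n^*(k,N,\epsilon)/(k\ln(N/k))$, to three significant figures.}
\label{tab:J}
\end{table}

For example, Cai and Zhang \cite{CZ} proved that $\ell^1$ minimisation recovers every $s$-sparse vector if $R(2s,n,N;A)<1/\sqrt2$, and that $1/\sqrt2$ cannot be increased. In the sparse asymptotics this condition requires $n\ge(2/J(1/\sqrt2)-o(1))\,s\ln(N/s)$, where $2/J(1/\sqrt2)\approx10.73$. The polytope analysis of Donoho and Tanner \cite{DT} shows that, for Gaussian matrices with $n/N$ small, recovery of all $s$-sparse vectors already holds with the constant $2e\approx5.44$. This loss of nearly a factor of two cannot be removed by sharper RIC estimates or by a better choice of matrix.

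\section{Appendix}\label{sec:appendix}
We first collect some estimates for the norm $\kn{\cdot}$, then prove Proposition~\ref{prop:sample}, and finally deduce the three theorems.

\subsection{Estimates for spread vectors}
Call a vector $y$ \emph{spread} if $\|y\|_1\le1$ and $\|y\|_\infty\le1/k$, and write $D_y$ for the diagonal matrix with diagonal $y$. Every entry of a matrix $M$ is at most $\kn{M}$ in absolute value, and every row or column $v$ of $M$ has $\kn{v}\le\kn{M}$. For a positive semidefinite matrix the norm is attained on a principal submatrix, so
\begin{equation}\label{eq:mono}
0\preceq M\preceq M'\quad\text{implies}\quad\kn{M}\le\kn{M'}.
\end{equation}

\begin{lemma}\label{lem:spread}
Let $y,y'$ be spread. Let the matrices $M,M'$ and the vectors $v,v',v''$ all have $\kn{\cdot}\le1$. Then
\begin{itemize}
\item[\rm(a)] $\kn{MD_yM'}\le1/k$;
\item[\rm(b)] $|y^TMy'|\le1/k$;
\item[\rm(c)] $\sum_i|y_iv_iv_i'|\le1/k$ and $\sum_i|y_iv_i|\le k^{-1/2}$;
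\item[\rm(d)] $\sum_i|y_iv_iv'_iv''_i|\le\|y\|_\infty+k^{-3/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
The extreme points of the set of spread vectors have at most $k$ nonzero entries, each equal to $\pm1/k$. For such vectors (a), (b) and (c) follow directly from the definition of the norm, and the left sides are convex in each of $y$ and $y'$. For (d), H\"older's inequality reduces us to $v=v'=v''$. The $k$ largest entries of $v$ contribute at most $\|y\|_\infty$. All other entries are at most $k^{-1/2}$ in absolute value and contribute at most $k^{-3/2}$.
\end{proof}

For $N\times N$ matrices, part (a) with $y=(1/N,\dots,1/N)$ gives
\begin{equation}\label{eq:product}
\kn{MM'}\le(N/k)\kn{M}\kn{M'}.
\end{equation}

\subsection{Proof of Proposition \ref{prop:sample}}
In this subsection $\ell$ is sufficiently large in terms of $\bar c$ and $\bar q$, and constants in $O(\cdot)$ may depend on $\bar c$ and $\bar q$. We write $f\lesssim g$ if $f\le\ell^Cg$ for an absolute constant $C$; a factor $O(1)$ is absorbed by one extra power of $\ell$. Until the last step we use only $C_0\ge13$, so the exponents $C$ do not depend on $C_0$. The construction of $X$ will not involve $G$, and we normalise $\kn{G}=1$.

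\subsubsection{Removing the large entries}
Let $E$ agree with $B$ at the entries exceeding $k/(N\ell)$ in absolute value, and vanish elsewhere. If a row of $E$ has $d$ nonzero entries, then \eqref{eq:Bhyp} gives $\min(d,k)\le\ell^{12}<k$. Hence every row of $E$ has absolute sum at most $\ell^{11}k/N$. As $E$ is symmetric, its spectral norm obeys the same bound.

Put $B'=B-E$, so that $B^2-B'^2=BE+EB'$. By \eqref{eq:product}, the entries of $G$, $GB$ and $B'G$ are $\lesssim1$ in absolute value, while $\sum_{i,j}|E_{ij}|\lesssim k$. Replacing $B$ by $B'$ thus changes the normalised trace in \eqref{eq:sample} by $\lesssim k/N=e^{-\ell}$. At the cost of this error we assume from now on that
\begin{equation}\label{eq:Bnew}
\|B\|_F^2\le2k\ell,\qquad\kn{B}\lesssim k/N,\qquad\max_{i,j}|B_{ij}|\le k/(N\ell).
\end{equation}

\subsubsection{The selection procedure}
Fix $\eta\in(0,1/10)$ with $\|\bar q\|_F^2\le1-10\eta$, and let $\bar q_r$ be the $r$th row of $\bar q$. Divide $\{1,\dots,k\}$ into consecutive intervals $P_1,\dots,P_m$ with
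\[
|P_r|\ge k\max\left\{\frac{\|\bar q_r\|_2^2}{1-8\eta},\ \frac\eta m\right\}.
\]
This is possible because the right sides sum to at most $(1-\eta)k$. Let $\Pi$ be the $k\times m$ matrix with orthonormal columns $|P_r|^{-1/2}\mathbf{1}_{P_r}$. Put $c=\Pi\bar c$, $q=\Pi\bar q\,\Pi^T$ and $\kappa_{ts}=kq_{ts}$. Then $q$ is strictly lower triangular, and
\begin{gather}
\|c\|_2=1,\qquad c^Tqc=a,\qquad\|q^Tc\|_2^2=b,\label{eq:cq}\\
c_t=O(k^{-1/2}),\qquad\kappa_{ts}=O(1),\qquad\sum_s\kappa_{ts}^2\le(1-8\eta)k.\label{eq:kappa}
\end{gather}

Next give the coordinate $j$ the weight
\[
\mu_j:=(1-3\eta)\frac{\|Be_j\|_2^2}{2k\ell}+\frac\eta N .
\]
By \eqref{eq:product} and \eqref{eq:Bnew}, $\sum_j\mu_j\le1-2\eta$ and $\mu_j\lesssim1/N$. Let $\cI=\{1,\dots,N\}\times\{+,-\}$. For $i=(j,\pm)\in\cI$ put $p_i=\mu_j/2$, and let $\Phi$ be the $N\times\cI$ matrix whose $i$th column is $\pm(N\mu_j)^{-1/2}e_j$. Then
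\begin{equation}\label{eq:Phi}
\Phi p=0\quad\text{and}\quad\Phi D_p\Phi^T=I/N.
\end{equation}
Define the symmetric $\cI\times\cI$ matrices
\[
T:=(N/k)\,\Phi^TB\Phi\quad\text{and}\quad H:=\Phi^TG\Phi .
\]
Any $k$ columns of $\Phi$ form a matrix with at most $k$ nonzero rows and spectral norm at most $\sqrt{2/\eta}$. Hence
\begin{equation}\label{eq:TH}
\kn{T}\lesssim1,\qquad\kn{H}\lesssim1,\qquad\max_{i,l}|T_{il}|\le1/(\eta\ell).
\end{equation}
For $i=(j,\pm)$, \eqref{eq:Phi} gives $\sum_lp_lT_{il}^2=\|Be_j\|_2^2/(k^2\mu_j)\le2\ell/((1-3\eta)k)$. Together with \eqref{eq:kappa}, this yields
\begin{equation}\label{eq:budget}
\sum_s\kappa_{ts}^2\sum_lp_lT_{il}^2\le2(1-5\eta)\ell\qquad\text{for all $t$ and $i$.}
\end{equation}

We now define random vectors $y_t(s)\in\mathbb{R}^{\cI}$ for $1\le t\le k$ and $0\le s\le k$. The vector $y_t(s)$ holds the selection probabilities for step $t$ as they stand after step $s$. Its active part $z_t(s)$ is defined, with $W:=e^{(1-\eta)\ell}$, by
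\[
z_{t,i}(s):=\begin{cases}y_{t,i}(s)&\text{if }y_{t,i}(s)\le Wp_i\text{ and }\|y_t(s)\|_1\le1-\eta,\\0&\text{otherwise.}\end{cases}
\]
Start from $y_t(0)=p$ for all $t$. At step $s=1,\dots,k$ put $\pi_s:=y_s(s-1)$. Draw $Y_s\in\mathbb{R}^\cI$ equal to the basis vector $e_i$ with conditional probability $\pi_{s,i}$, and equal to $0$ with the remaining probability. Put $\xi_s:=Y_s-\pi_s$ and $\Delta_s:=T\xi_s$, and update
\begin{equation}\label{eq:update}
y_{t,i}(s):=y_{t,i}(s-1)+\kappa_{ts}\,z_{t,i}(s-1)\,\Delta_{s,i}.
\end{equation}
Since $\kappa_{ts}=0$ for $s\ge t$, we have $y_t(s)=\pi_t$ for all $s\ge t-1$. The output of the procedure is
\[
X:=\sum_{t=1}^kc_t\,\Phi Y_t\in\chi^N(k).
\]

We check by induction that the procedure is well defined. As $\|\xi_s\|_1\le2$, \eqref{eq:kappa} and \eqref{eq:TH} give
\begin{equation}\label{eq:Delta}
|\kappa_{ts}\Delta_{s,i}|=O(1/\ell)\le\eta\quad\text{and}\quad\kn{\Delta_s}\lesssim1.
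\end{equation}
Thus an update multiplies each active entry by a factor in $[1-\eta,1+\eta]$ and leaves the other entries unchanged. It follows that all entries stay positive, that $\|y_t(s)\|_1\le1$, and that $y_{t,i}(s)\le2Wp_i\lesssim e^{-\eta\ell}/k$. In particular, with
\[
\omega:=k^{-1/2}+e^{-\eta^2\ell},
\]
\emph{all $y_t(s)$ and $z_t(s)$ are spread and have entries at most $\omega/k$.} For these vectors the bound in Lemma~\ref{lem:spread}(d) is at most $2\omega/k$.

Write $\E_{s-1}$ for expectation given the first $s-1$ steps. Then $\E_{s-1}\xi_s=0$, so each $y_t(\cdot)$ is a martingale, and $\E_{s-1}\xi_s\xi_s^T=D_{\pi_s}-\pi_s\pi_s^T$. By \eqref{eq:mono} and Lemma~\ref{lem:spread}(a),
\begin{equation}\label{eq:K}
K_s:=\E_{s-1}\Delta_s\Delta_s^T\preceq TD_{\pi_s}T\quad\text{and}\quad\kn{K_s}\lesssim1/k.
\end{equation}

\subsubsection{Two martingale estimates}
The first estimate shows that little mass is frozen.

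\begin{lemma}\label{lem:frozen}
For all $t$ and $s$, $\E\|y_t(s)-z_t(s)\|_1\lesssim\omega^{1/2}$.
\end{lemma}

\begin{proof}
Fix $t$ and abbreviate $y=y_t$, $z=z_t$. By the definition of $z$,
\begin{equation}\label{eq:split}
\|y(s)-z(s)\|_1\le\mathbf{1}\{\|y(s)\|_1>1-\eta\}+\sum_iy_i(s)\mathbf{1}\{y_i(s)>Wp_i\}.
\end{equation}
The martingale $\|y(\cdot)\|_1$ starts at a value at most $1-2\eta$. Its increment at step $u$ has conditional variance $\kappa_{tu}^2z(u-1)^TK_uz(u-1)\lesssim k^{-2}$, by Lemma~\ref{lem:spread}(b). By Chebyshev's inequality, the first term in \eqref{eq:split} has expectation $\lesssim1/k$.

For the second term introduce the predictable process
\[
V_i(s):=\sum_{r\le s}\kappa_{tr}^2\sum_l\pi_{r,l}T_{il}^2 .
\]
For $x=O(1/\ell)$, Taylor's theorem gives $(1+x)^{1+\eta}\le1+(1+\eta)x+\frac\eta2(1+2\eta)x^2$. By \eqref{eq:update}, \eqref{eq:Delta} and \eqref{eq:K}, the process
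\[
(y_i(s)/p_i)^{1+\eta}\exp\left(-\tfrac\eta2(1+2\eta)V_i(s)\right)
\]
is therefore a supermartingale started at $1$. With $V_*:=2(1-4\eta)\ell$ we obtain
\begin{equation}\label{eq:good}
\E\,y_i(s)\mathbf{1}\{y_i(s)>Wp_i,\ V_i(s)\le V_*\}\le p_iW^{-\eta}e^{\eta(1+2\eta)(1-4\eta)\ell}\le p_ie^{-\eta^2\ell}.
\end{equation}
These terms sum to at most $\omega$. It remains to prove that
\begin{equation}\label{eq:bad}
\E\sum_iy_i(s)\mathbf{1}\{V_i(s)>V_*\}\lesssim\omega^{1/2}.
\end{equation}

For $r\le s$ and $i\in\cI$ consider the martingale
\[
Z_{r,i}(u):=k\sum_lT_{il}^2\,(y_{r,l}(u)-p_l).
\]
It starts at $0$, and $|Z_{r,i}(u)|\lesssim1$ by Lemma~\ref{lem:spread}(c). Its increment at step $u$ is $\nu^T\Delta_u$, where $\nu_l=k\kappa_{ru}T_{il}^2z_{r,l}(u-1)$. Lemma~\ref{lem:spread}(c) gives $\|\nu\|_1\lesssim1$. Lemma~\ref{lem:spread}(d), applied to two copies of the $i$th row of $T$ and one row of $K_u$, gives $\|K_u\nu\|_\infty\lesssim\omega/k$. Since $y_i(u)\le2y_i(u-1)$,
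\begin{align*}
&\E_{u-1}\big[y_i(u)Z_{r,i}(u)^2\big]-y_i(u-1)Z_{r,i}(u-1)^2\\
&\qquad\le2Z_{r,i}(u-1)\,\kappa_{tu}z_i(u-1)(K_u\nu)_i+2y_i(u-1)\,\nu^TK_u\nu
\ \lesssim\ y_i(u-1)\,\frac\omega k .
\end{align*}
Summing over $i$ and $u\le s$ gives $\E\sum_iy_i(s)Z_{r,i}(s)^2\lesssim\omega$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:Z}
\E\sum_iy_i(s)|Z_{r,i}(s)|\lesssim\omega^{1/2}.
\end{equation}
Finally, $y_r(s)=\pi_r$ for $r\le s$, so \eqref{eq:budget} gives
\[
V_i(s)\le2(1-5\eta)\ell+\frac1k\sum_{r\le s}\kappa_{tr}^2|Z_{r,i}(s)|.
\]
If $V_i(s)>V_*$, the last term exceeds $2\eta\ell$. Markov's inequality and \eqref{eq:Z} now give \eqref{eq:bad}.
\end{proof}

The second estimate concerns the multilinear forms that occur in $\E X^TGX$. For $d\in\{1,2,3\}$ and deterministic $\cI\times\cI$ matrices $M_1,\dots,M_d$ with $\kn{M_j}\le1$, put
\[
\Lambda(v_1,\dots,v_d):=k^{d-1}\tr(D_{v_1}M_1\cdots D_{v_d}M_d).
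\]
If $v_2,\dots,v_d$ are spread, Lemma~\ref{lem:spread}(a) bounds the entries of $M_1D_{v_2}\cdots D_{v_d}M_d$ by $k^{1-d}$. By cyclicity of the trace,
\begin{equation}\label{eq:Lip}
|\Lambda(v_1,\dots,v_d)|\le\|v_j\|_1\quad\text{if all arguments other than $v_j$ are spread.}
\end{equation}

\begin{lemma}\label{lem:cycle}
For all $t_1,\dots,t_d$ and $s$,
\[
\big|\E\Lambda(y_{t_1}(s),\dots,y_{t_d}(s))-\Lambda(p,\dots,p)\big|\lesssim\omega .
\]
\end{lemma}

\begin{proof}
It suffices to show that step $u$ changes the expectation by $\lesssim\omega/k$. Insert \eqref{eq:update} and expand by multilinearity. Terms containing exactly one increment have conditional mean zero. After a cyclic relabelling, each term containing two or three increments is an $O(1)$ multiple of
\begin{equation}\label{eq:term}
k\sum_{i,j}z_iz'_j\,\Delta_{u,i}\Delta_{u,j}\,(M_1)_{ij}\widetilde M_{ji},
\end{equation}
where $z=z_{t_1}(u-1)$, $z'=z_{t_2}(u-1)$, and $\widetilde M$ is as follows.

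With two increments, $\widetilde M=M_2$ if $d=2$, and $\widetilde M=kM_2D_{y_{t_3}(u-1)}M_3$ if $d=3$. In both cases $\widetilde M$ is determined before step $u$ and $\kn{\widetilde M}\le1$. Conditional expectation replaces $\Delta_{u,i}\Delta_{u,j}$ by $(K_u)_{ij}$. For each $i$, Lemma~\ref{lem:spread}(d) and \eqref{eq:K} give
\[
\sum_jz'_j\,|(K_u)_{ij}(M_1)_{ij}\widetilde M_{ji}|\lesssim\omega/k^2.
\]
Since $\|z\|_1\le1$, the conditional mean of \eqref{eq:term} is $\lesssim\omega/k$ in absolute value.

With three increments, $\widetilde M=kM_2D_vM_3$, where $v_l=z_{t_3,l}(u-1)\Delta_{u,l}$. By \eqref{eq:Delta} and Lemma~\ref{lem:spread}(c), $\|v\|_1\lesssim k^{-1/2}\le\omega$ and $\|v\|_\infty\lesssim\omega/k$. Hence $\kn{\widetilde M}\lesssim\omega$ by Lemma~\ref{lem:spread}(a). Now use $2|\Delta_{u,i}\Delta_{u,j}|\le\Delta_{u,i}^2+\Delta_{u,j}^2$. Two applications of Lemma~\ref{lem:spread}(c) give
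\[
k\sum_iz_i\Delta_{u,i}^2\sum_jz'_j\,|(M_1)_{ij}\widetilde M_{ji}|\lesssim k\cdot\frac1k\cdot\frac\omega k ,
\]
and the sum with $\Delta_{u,j}^2$ is bounded in the same way. So \eqref{eq:term} is again $\lesssim\omega/k$ in absolute value.
\end{proof}

\subsubsection{The second moments of $X$}
Summing \eqref{eq:update} gives
\[
Y_t=\xi_t+p+\sum_{s<t}kq_{ts}D_{z_t(s-1)}T\xi_s.
\]
Because $\Phi p=0$, it follows that
\[
X=\Phi\sum_{s=1}^k(c_sI+kD_{g_s}T)\,\xi_s,\qquad g_s:=\sum_tc_tq_{ts}\,z_t(s-1).
\]
The vector $g_s$ is determined before step $s$, so this is a sum of martingale differences. Therefore
\[
\E X^TGX=\sum_{s=1}^k\E\big[\tr(D_{\pi_s}\Theta_s)-\pi_s^T\Theta_s\pi_s\big],
\]
where $\Theta_s:=(c_sI+kTD_{g_s})H(c_sI+kD_{g_s}T)$.

By \eqref{eq:kappa}, $\sum_t|c_tq_{ts}|=O(k^{-1/2})$, so $g_s$ is $O(k^{-1/2})$ times a spread vector. Expanding $\Theta_s$ and applying Lemma~\ref{lem:spread}(a) gives $\kn{\Theta_s}\lesssim1/k$. By Lemma~\ref{lem:spread}(b), $\sum_s|\pi_s^T\Theta_s\pi_s|\lesssim1/k$.

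In the remaining term, write $z_t$ for $z_t(s-1)$ and recall that $\pi_s=y_s(s-1)$. Then
\begin{align*}
\tr(D_{\pi_s}\Theta_s)={}&c_s^2\tr(D_{\pi_s}H)+2c_s\sum_tc_tq_{ts}\;k\tr(D_{\pi_s}HD_{z_t}T)\\
&+\sum_{t,t'}c_tq_{ts}\,c_{t'}q_{t's}\;k^2\tr(D_{\pi_s}TD_{z_t}HD_{z_{t'}}T).
\end{align*}
Up to a factor $\lesssim1$, each trace with its power of $k$ is a form $\Lambda$. By \eqref{eq:Lip} and Lemma~\ref{lem:frozen}, replacing $z_t$ and $z_{t'}$ by $y_t(s-1)$ and $y_{t'}(s-1)$ changes its expectation by $\lesssim\omega^{1/2}$. By Lemma~\ref{lem:cycle}, replacing all the vectors by $p$ then changes it by $\lesssim\omega$. The coefficients of these forms have total absolute value $O(1)$, even after summation over $s$. By \eqref{eq:Phi}, the values of the forms at $p$ are
\begin{gather*}
\tr(D_pH)=\frac{\tr G}N,\qquad k\tr(D_pHD_pT)=\frac{\tr(GB)}N,\\
k^2\tr(D_pTD_pHD_pT)=\frac{\tr(GB^2)}N .
\end{gather*}
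By \eqref{eq:cq}, their coefficients sum to $1$, $2a$ and $b$, respectively.

Including the truncation error, the left side of \eqref{eq:sample} is thus at most
\[
\ell^C\omega^{1/2}\le\ell^C\big(k^{-1/4}+e^{-\eta^2\ell/2}\big)
\]
for an absolute constant $C\ge1$. With $C_0:=4C+12$ this is at most $\ell^{-2}$ for large $\ell$. This proves Proposition~\ref{prop:sample}.\hfill$\blacksquare$

\subsection{Proof of the main results}

\subsubsection{Proof of Theorem \ref{thm:lower}}
By passing to subsequences we may assume that $\tau$ converges to some $\tau_0\ge0$. Fix $\theta\in(0,1/2)$. Functions of symmetric matrices are defined by applying them to the eigenvalues.

\emph{Case 1: $\tau_0>0$.} Here $n\le k\ell/\tau$, so $n/N\to0$ and $k\ell/n\to\tau_0$. Fix $\lambda$ with $\psi(\lambda)<\tau_0$, and fix $\sigma>0$ with $2\psi(\lambda)<\sigma^2<2\tau_0$. By Lemma~\ref{lem:drift} we can fix $m$ so that $\|Q\|_F<\sigma$ and $\|\bar c+Q^T\bar c\|_2^2$ is within $\theta$ of $\lambda$. Put
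\[
M=A^TA,\quad h=\theta N/n,\quad F=\min(M/h,1),\quad B=\sigma F,\quad\bar q=Q/\sigma .
\]
Since $M$ has rank at most $n$, we have $\|B\|_F^2\le\sigma^2n\le2k\ell$ eventually. Since $0\preceq F\preceq M/h$, \eqref{eq:mono} gives $\kn{B}\le\sigma(1+U(A))/h=O(\ell^2k/N)$. Thus \eqref{eq:Bhyp} holds. Let $X$ be the vector given by Proposition~\ref{prop:sample}.

Testing against $I$ gives $\E\|X\|_2^2=1+O(n/N)+O(\ell^{-2})\to1$. The eigenvalues of $M$ sum to $N$, and those below $h$ sum to at most $nh=\theta N$. Hence $\tr(MF)$ and $\tr(MF^2)$ both lie in $[(1-\theta)N,N]$. Moreover $1+2a\sigma+b\sigma^2=\|\bar c+Q^T\bar c\|_2^2$, and $|a|,b\le1$. Testing against $M$, for which $\kn{M}=O(\ell)$, therefore gives
\[
\big|\E\|AX\|_2^2-\lambda\big|\le(1+\sigma)^2\theta+o(1).
\]
Since $\theta$ is arbitrary, \eqref{eq:ratio} yields
\[
\limsup\,(1-L(A))\le\lambda\le\liminf\,(1+U(A)).
\]
Letting $\lambda$ tend to $\lambda^{min}(\tau_0)$ and to $\lambda^{max}(\tau_0)$ proves the two bounds.

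\emph{Case 2: $\tau_0=0$.} Let $G=A^TA-I$. Then $\tr G=0$ and $G\succeq-I$, and \eqref{eq:three} gives $\kn{G}\le3\ell\sqrt\tau$. Put
\[
h=\frac{\theta N\sqrt\tau}{k\ell},\qquad F=\min(G,h),\qquad\zeta=\tr(G-F)\ge0,
\]
and define $\Psi\ge0$ by $\Psi^2=\tr(GF)=\|F\|_F^2+h\zeta$. The matrix $F$ has $N-n$ eigenvalues equal to $-1$, and its other $n$ eigenvalues sum to $N-n-\zeta$. Hence
\[
\|F\|_F^2\ge N-n+\frac{(N-n-\zeta)^2}n\ge\frac{N(N-n)}n-\frac{2(N-n)}n\,\zeta .
\]
Since $(N-n)/n=N\tau/(k\ell)$ and $\tau\to0$, eventually $h\ge2(N-n)/n$. It follows that
\begin{equation}\label{eq:Psi}
\Psi^2\ge\frac{N(N-n)}n=\frac{N^2\tau}{k\ell}.
\end{equation}

Let $\beta=\sqrt{2k\ell}/\Psi$ and $B=\pm\beta F$, so that $\|B\|_F^2\le2k\ell$. By \eqref{eq:Psi},
\begin{equation}\label{eq:beta}
\beta\le\frac{\sqrt2\,k\ell}{N\sqrt\tau},\qquad\beta h\le\sqrt2\,\theta,\qquad\beta^2\le\frac{2k\ell}{N-n}\to0,\qquad\frac{\beta\Psi^2}N\ge\sqrt{2\tau}.
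\end{equation}
From $0\preceq G-F\preceq G^2/h$, \eqref{eq:mono} and \eqref{eq:product} we get
\[
\kn{F}\le\kn{G}+\frac N{kh}\kn{G}^2=O(\ell^3\sqrt\tau).
\]
Thus $\kn{B}=O(\ell^4k/N)$ and \eqref{eq:Bhyp} holds. Fix $m\ge2$ and apply Proposition~\ref{prop:sample} with the choice \eqref{eq:flat}, obtaining vectors $X_\pm$.

Since $|\tr B|\le\sqrt N\|B\|_F=o(N)$ and $\tr B^2=o(N)$, testing against $I$ gives $\E\|X_\pm\|_2^2\to1$. The eigenvalues of $GF$ are nonnegative and those of $F$ lie in $[-1,h]$, so $|\tr(GF^2)|\le\max(h,1)\Psi^2$. Testing against $G$ and using \eqref{eq:beta} gives
\begin{align*}
\pm\E X_\pm^TGX_\pm&\ge\big(2a-\beta\max(h,1)\big)\frac{\beta\Psi^2}N-\frac{3\sqrt\tau}\ell\\
&\ge2\left(1-\frac1m-\theta-o(1)\right)\sqrt\tau .
\end{align*}
As $m$ and $\theta$ are arbitrary, \eqref{eq:ratio} shows that $U(A)$ and $L(A)$ are both at least $(2-o(1))\sqrt\tau$. This is the claim, because $\cU(\tau)\sim\cL(\tau)\sim2\sqrt\tau$.\hfill$\blacksquare$

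\subsubsection{Proof of Theorem \ref{thm:random}}
Fix a small $\theta>0$, and let $\lambda$ be either $1+(1+\theta)\cU(\tau)$ or $1-(1+\theta)\cL(\tau)$. Both values are positive because $\tau$ is bounded. Convexity of $\psi$ gives $\psi(\lambda)\ge(1+\theta)\tau$. For a fixed unit vector $x$, let $P_\lambda$ denote $\PP(\|Ax\|_2^2\ge\lambda)$ if $\lambda>1$ and $\PP(\|Ax\|_2^2\le\lambda)$ if $\lambda<1$.

For Gaussian $A$, the Chernoff bound for the $\chi^2$ distribution is $P_\lambda\le e^{-n\psi(\lambda)}$. For a random tight frame, put $\lambda'=1-n(\lambda-1)/(N-n)$, and note that $(\lambda'-1)^2=O(k\ell/(N-n))\to0$. The bound of Dasgupta and Gupta \cite[Lemma 2.2]{DG} states that
\[
P_\lambda\le\lambda^{n/2}(\lambda')^{(N-n)/2}=\exp\big(-n\psi(\lambda)-(N-n)\psi(\lambda')\big).
\]
We claim that for both ensembles
\begin{equation}\label{eq:tail}
P_\lambda\le e^{-(1+\theta-o(1))k\ell}.
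\end{equation}
If $n/N\to0$, this follows from $n\tau=k\ell(1-n/N)$. Along a subsequence on which $n/N$ is bounded below, $\tau\to0$ and so $\lambda\to1$. Then $\psi(\lambda')\sim\psi(\lambda)n^2/(N-n)^2$, and
\[
n\psi(\lambda)+(N-n)\psi(\lambda')\sim\frac{nN}{N-n}\,\psi(\lambda)=\frac{k\ell}\tau\,\psi(\lambda).
\]
This again gives \eqref{eq:tail}.

For each support of size $k$, choose a $1/\ell$-net of the corresponding unit sphere with at most $(3\ell)^k$ points. There are $e^{(1+o(1))k\ell}$ points in all. By \eqref{eq:tail}, with probability tending to one $\|Ax'\|_2^2$ lies between the two values of $\lambda$ at every net point $x'$. Each unit vector $x\in\chi^N(k)$ has a net point $x'$ with $|\|Ax\|_2^2-\|Ax'\|_2^2|\le2R(A)/\ell$. Thus
\[
U(A)\le(1+\theta)\cU(\tau)+2R(A)/\ell,\qquad L(A)\le(1+\theta)\cL(\tau)+2R(A)/\ell .
\]
Both $\cU(\tau)$ and $\cL(\tau)$ are of exact order $\sqrt\tau$. Hence $R(A)=O(\sqrt\tau)$, and the upper bounds follow.

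Theorem~\ref{thm:lower} now supplies the lower bounds. A random tight frame has $\|A\|_F^2=N$. A Gaussian matrix has $\|A\|_F^2/N=1+O((nN)^{-1/2})=1+o(\sqrt\tau)$ in probability, so normalising it changes $L(A)$ and $U(A)$ by $o(\sqrt\tau)$.\hfill$\blacksquare$

\subsubsection{Proof of Theorem \ref{thm:opt}}
If a nonzero matrix has RICs $L$ and $U$, the smallest symmetric RIC among its scalar multiples is
\[
f(L,U):=\frac{U+L}{2+U-L}.
\]
This function is nondecreasing in each variable, and $f(\cL(\tau),\cU(\tau))=\cR(\tau)$. Multiplying $\cL(\tau)$ and $\cU(\tau)$ by factors $1+o(1)$ changes this value by a factor $1+o(1)$. Rescaling a random tight frame therefore gives $R^*\le(1+o(1))\cR(\tau)$, by Theorem~\ref{thm:random}.

For the reverse inequality, let $A$ attain $R^*$. We may assume that $R^*\le\cR(\tau)$, a quantity that is $O(\sqrt\tau)$ and bounded away from one. The squared column norms of $A$ lie in $[1-R^*,1+R^*]$. Hence $A'=\sqrt NA/\|A\|_F$ satisfies $R(A')\le2R^*/(1-R^*)=O(\sqrt\tau)$. Theorem~\ref{thm:lower} applies to $A'$ and gives
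\[
R^*\ge f(L(A'),U(A'))\ge(1-o(1))\cR(\tau).
\]
This proves \eqref{eq:Rstar}.

For \eqref{eq:nstar}, let $\epsilon\in(0,\epsilon_0]$ vary arbitrarily along the sequence, and put $n_0=[1/N+J(\epsilon)/(k\ell)]^{-1}$. Then $n_0<N$ and $k\ell/n_0=O(1)$, so $n_0\to\infty$. Fix $\theta\in(0,1)$. Since $\cR$ is continuous, strictly increasing and asymptotic to $2\sqrt\tau$ at zero, there is a $\gamma>0$, depending only on $\theta$ and $\epsilon_0$, with
\[
\cR\left(\frac{J(\epsilon)}{1-\theta}\right)\ge(1+\gamma)\epsilon\quad\text{and}\quad\cR\left(\frac{J(\epsilon)}{1+\theta}\right)\le(1-\gamma)\epsilon .
\]

First take $n=\lfloor(1-\theta)n_0\rfloor$. Then $(k,n,N)$ follows sparse asymptotics and $\tau\ge J(\epsilon)/(1-\theta)$. By \eqref{eq:Rstar}, eventually $R^*(k,n,N)>\epsilon$. Appending zero rows shows that $R^*$ is nonincreasing in $n$, so $n^*>n$.

Next take $n=\lceil(1+\theta)n_0\rceil$. If $n\ge(1-\theta)N$, the identity matrix gives $n^*\le N\le n/(1-\theta)$. Along the remaining terms $(k,n,N)$ follows sparse asymptotics and $\tau\le J(\epsilon)/(1+\theta)$, so eventually $R^*(k,n,N)<\epsilon$ and $n^*\le n$. Letting $\theta\to0$ proves \eqref{eq:nstar}.\hfill$\blacksquare$

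\end{document}
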